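\documentclass{amsart}
\usepackage{mathtools,amssymb,enumitem}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Kam}{K_0^{\mathrm{am}}}

\begin{document}

\title[MF approximations of amalgams over amenable subgroups]{Finite dimensional approximations of amalgamated free products over amenable subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{46L05, 46L80, 20E08}

\begin{abstract}
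	Hayes conjectured that a free product of two matricial field (MF) groups, amalgamated over an amenable subgroup, is MF. We prove this for all exact groups, and more generally for groups which embed coarsely into Hilbert space. We also prove it for arbitrary MF groups when the subgroup is torsion-free and has no rational homology in positive degrees divisible by four. Both results hold for graphs of groups. In particular, all graphs of amenable groups and all $3$-manifolds have MF fundamental groups.
\end{abstract}

\maketitle

\section{Introduction}

Much of the analytic information about a discrete group $G$ is carried by its left regular representation $\lambda^G$ and by the $C^*$-algebra $C^*_\lambda(G)$ which it generates. It is natural to ask how much of this information can be seen in matrices. Asking only for the trace to be approximated leads to hyperlinearity. Asking for operator norms as well leads to the following property, which has its origin in the MF algebras of Blackadar and Kirchberg (\cite{BK}). We write $\tr_d$ for the normalized trace on the matrix algebra $M_d$ and $U(d)$ for its unitary group.

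\begin{definition}[{\cite[Definition~1.1]{Sch23}}]\label{def:MF}
	A group $G$ is \emph{matricial field (MF)} if, given a finite set $\mathcal G \subseteq G$ and $\epsilon > 0$, one can find $d \in \mathbb N$ and $u \colon G \to U(d)$ such that
	\begin{enumerate}
		\item $\|u_{gh} - u_gu_h\| < \epsilon$ for $g, h \in \mathcal G$,
		\item $|\tr_d(u_g)| < \epsilon$ for $g \in \mathcal G \setminus \{1\}$, and
		\item the norms of $\sum_{g \in \mathcal G} c_gu_g$ and $\sum_{g \in \mathcal G} c_g\lambda^G_g$ differ by less than $\epsilon$ whenever the scalars $c_g$ have modulus at most $1$.
	\end{enumerate}
\end{definition}

The property is local, and it passes to subgroups and to finite index overgroups. It is now known that some groups are not MF (see the appendix of \cite{FSS} for an account). On the positive side, free groups (\cite{HT}), amenable groups (\cite{TWW}), and right-angled Artin groups (\cite{MT}) are MF, as are free products of MF groups (\cite{CM, Hayes}) and semidirect products of amenable groups by free groups (\cite{RS}). Further extensions are treated in \cite{GKM}. For amalgamated free products, the guiding problem is the following.

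\begin{conjecture}[Hayes; see {\cite[Conjecture~1.2]{Sch23}}]\label{conj}
	The amalgamated free product $G *_A H$ is MF whenever $G$ and $H$ are MF and $A$ is amenable.
\end{conjecture}

Schafhauser proved this in \cite{Sch23} when $G$ and $H$ are amenable and $A$ is normal in both. Gao, Kunnawalkam Elayavalli, Manzoor, and Patchell showed in \cite{GKMP} that doubles $G *_A G$ of MF groups over separable subgroups are MF. Gao, Junge, Kunnawalkam Elayavalli, Patchell, and Robert then established the conjecture for all doubles $G *_A G$ in \cite{GJKPR}. For distinct amenable groups $G$ and $H$ and an arbitrary common subgroup $A$, Shulman proved in \cite{Shulman} that the \emph{full} $C^*$-algebra of $G *_A H$ is MF; this gives no control of the reduced norm in Definition~\ref{def:MF}.

Our main result proves the conjecture for all exact groups, with no condition on the amenable subgroup or on the way it sits in the two factors.

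\begin{theorem}\label{thm:main}
	If $G$ and $H$ are exact MF groups with a common amenable subgroup $A$, then $G *_A H$ is MF. More generally, a group acting on a tree without inversions is MF provided that the edge stabilizers are amenable and the vertex stabilizers are exact and MF. In both statements, exactness may be weakened to the condition that every countable subgroup embeds coarsely into Hilbert space.
\end{theorem}

Thus HNN extensions are included, and the fundamental group of any graph of amenable groups is MF. Examples are the Baumslag--Solitar groups and the Baumslag--Gersten group. Theorem~\ref{thm:main} will be deduced from the next result, in which graphs of groups are understood to be connected. The notion of a $\gamma$-element is recalled in Section~\ref{sec:prelim}; every countable group which embeds coarsely into Hilbert space has one.

\begin{theorem}\label{thm:graph}
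	Let $\Gamma$ be the fundamental group of a countable graph of countable groups with amenable edge groups. Suppose that each vertex group $G_v$ is MF and satisfies at least one of the following conditions.
	\begin{enumerate}[label=\textup{(\alph*)}]
		\item\label{cond:gamma} $G_v$ has a $\gamma$-element.
		\item\label{cond:hom} Every edge group $A$ at $v$ is torsion-free and has $H_{4k}(A; \mathbb Q) = 0$ for all $k \geq 1$.
	\end{enumerate}
	Then $\Gamma$ is MF.
\end{theorem}

Condition~\ref{cond:hom} asks nothing more of the vertex groups. For instance, it gives Conjecture~\ref{conj} for arbitrary MF groups when $A$ is $\mathbb Z$, $\mathbb Z^2$, or $\mathbb Z^3$. It also has the following consequence. Non-positively curved $3$-manifolds were treated in \cite[Corollary~1.4]{GKMP}, where a stronger approximation property is obtained.

\begin{corollary}\label{cor:3mfd}
	The fundamental group of every connected $3$-manifold is MF.
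\end{corollary}

The proof has two parts. Let $\cQ_\omega$ be the norm ultrapower of the universal UHF algebra $\cQ$, and call a unital trace-preserving $^*$-homomorphism $C^*_\lambda(G) \to \cQ_\omega$ an \emph{MF embedding} of $G$. The first part shows that the only obstruction to Conjecture~\ref{conj} lies in $K_0$.

\begin{theorem}\label{thm:criterion}
	The fundamental group of a countable graph of countable groups with amenable edge groups is MF if and only if the vertex groups have MF embeddings such that, for each edge group $A$, the two resulting maps $K_0(C^*_\lambda(A)) \to K_0(\cQ_\omega)$ coincide.
\end{theorem}

This contains the theorem on doubles from \cite{GJKPR}, and it may be compared with Shulman's criterion for full amalgamated free products in \cite{Shulman}. As in \cite{Sch23}, the classification results of \cite{Sch20} are used to match the embeddings on the edge groups.

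The second part removes the obstruction. In \cite{Sch23} it does not arise, because amenable groups embed into $\cQ$ itself and $K_0(\cQ)$ is determined by the trace. This is no longer true of $K_0(\cQ_\omega)$, as Voiculescu's almost commuting unitaries (\cite{Voi}) illustrate, and for a general MF group we have no control over the given approximations. We show that any MF embedding can be altered on a corner of trace zero so as to change its effect on $K_0$ by a Kasparov class. A $\gamma$-element supplies enough such classes. Conjecture~\ref{conj} is not settled here in full generality; Remark~\ref{rem:left} describes what remains.

\section{Notation and Preliminaries}\label{sec:prelim}

Traces are normalized, tensor products are spatial, and $\tr_G$ denotes the canonical trace on $C^*_\lambda(G)$. The map which a trace induces on $K_0$ is denoted by the same symbol. We regard a homomorphism out of $C^*_\lambda(G)$ also as a unitary representation of $G$. A unitary representation is \emph{tempered} if it extends to $C^*_\lambda(G)$. Temperedness is preserved by subrepresentations, direct sums, induction, and tensoring with an arbitrary unitary representation.

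Fix a free ultrafilter $\omega$ on $\mathbb N$ and write $B_\omega$ for the norm ultrapower of a $C^*$-algebra $B$. We will use Kirchberg's $\epsilon$-test (\cite[Lemma~3.1]{KR}): a countable system of norm conditions on bounded elements of an ultrapower has an exact solution if each finite subsystem has arbitrarily good approximate solutions.

Let $\cQ = \bigotimes_{d \geq 1} M_d$, and write $\tr$ for the trace on $\cQ$ and on $\cQ_\omega$. Projections over $\cQ$ are compared by their traces, and projections over $\cQ_\omega$ lift. Hence $\cQ_\omega$ has cancellation, and $K_0(\cQ_\omega)$ is the group of bounded sequences of rational numbers, two sequences being identified when they agree on a set in $\omega$. This is a totally ordered $\mathbb Q$-vector space, on which $\tr$ is the limit along $\omega$.

A countable group is MF if and only if it has an MF embedding (\cite[Proposition~2.2]{Sch23} and its proof). More generally, a trace on a unital $C^*$-algebra is \emph{MF} if every separable unital subalgebra has a unital trace-preserving $^*$-homomorphism into $\cQ_\omega$; see \cite{RS}. By the usual diagonal arguments, this property passes to matrix amplifications, closures of increasing unions, and ultrapowers.

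Let $\cT$ be the $C^*$-algebra generated by the creation operators $\ell_1, \ell_2, \ldots$ on the full Fock space over $\ell^2(\mathbb N)$, so that $\ell_i^*\ell_j = \delta_{ij}1$. Let $\cS \subseteq \cT$ be the unital subalgebra generated by the free semicircular elements $\ell_i + \ell_i^*$, equipped with its vacuum trace. This trace is MF by the theorem of Haagerup and Thorbj{\o}rnsen (\cite{HT}), and the permanence properties above give the following.

\begin{theorem}[cf.\ \cite{HT}]\label{thm:HT}
	The canonical trace on $(\cQ \otimes \cS)_\omega$ is MF.
\end{theorem}

We view $\cQ_\omega \subseteq (\cQ \otimes \cS)_\omega \subseteq (\cQ \otimes \cT)_\omega$. Two further results from the literature are needed. The first is a special case of Schafhauser's classification theorems.

\begin{theorem}[cf.\ \cite{Sch20}]\label{thm:class}
	If $A$ is a countable amenable group, then $\tr_A$ takes rational values on $K_0(C^*_\lambda(A))$, and two MF embeddings of $A$ which agree on $K_0$ are unitarily equivalent.
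\end{theorem}

\begin{proof}
	There is a unital trace-preserving embedding $C^*_\lambda(A) \to \cQ$ by \cite[Theorem~B]{Sch20}, which gives the first claim. By \cite[Proposition~4.3]{Sch20}, two unital, full, nuclear $^*$-homomorphisms from a separable, unital, exact $C^*$-algebra satisfying the UCT into $\cQ_\omega$ are unitarily equivalent if they agree on $K_0$ and on the trace. The algebra $C^*_\lambda(A)$ is nuclear and satisfies the UCT (\cite{Tu99}). MF embeddings are full because $\tr_A$ is faithful and every positive element of $\cQ_\omega$ with non-zero trace is full.
\end{proof}

For a countable group $G$, let $\Kam(G)$ be the subgroup of $K_0(C^*_\lambda(G))$ generated by the images of the groups $K_0(C^*_\lambda(A))$, where $A$ runs over the amenable subgroups of $G$. It is countable, it contains $[1]$, and $\tr_G$ is rational on it.

Meyer and Nest construct in \cite{MN}, for every countable group $G$, a separable $G$-$C^*$-algebra $P$ and a \emph{Dirac morphism} $\mathsf D \in KK^G(P, \mathbb C)$. They prove that the reduced crossed product $P \rtimes_\lambda G$ satisfies the UCT and that the map $K_*(P \rtimes_\lambda G) \to K_*(C^*_\lambda(G))$ induced by $\mathsf D$ is the Baum--Connes assembly map. We say that $G$ \emph{has a $\gamma$-element} if there is $\eta \in KK^G(\mathbb C, P)$ with $\eta \circ \mathsf D = 1_P$. This holds if $G$ embeds coarsely into Hilbert space (\cite{Tu04, EM}), and in particular if $G$ is exact (see \cite[Chapter~5]{BO}). The following consequence is all that we need.

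\begin{theorem}[cf.\ \cite{MN, HK}]\label{thm:gamma}
	Let $G$ be a countable group with a $\gamma$-element and let $D$ be a separable $C^*$-algebra with $K_0(D)$ divisible. Every homomorphism $f \colon \Kam(G) \to K_0(D)$ is the restriction of $\kappa_*$ for some $\kappa \in KK(C^*_\lambda(G), D)$.
\end{theorem}

\begin{proof}
	Use the same symbols for $\mathsf D$ and $\eta$ after descent to reduced crossed products. As $\eta \circ \mathsf D = 1$, the map $\mathsf D_* \eta_*$ is the identity on the range of the assembly map. This range contains $\Kam(G)$, since assembly is natural for inclusions of groups and is an isomorphism for amenable groups (\cite{HK}). By divisibility, $f$ extends to $K_0(C^*_\lambda(G))$. The UCT gives $\kappa' \in KK(P \rtimes_\lambda G, D)$ inducing $f \circ \mathsf D_*$ on $K_0$, and we take $\kappa = \kappa' \circ \eta$.
\end{proof}

\section{The proof of Theorem~\ref{thm:criterion}}

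We follow the conventions of \cite{Serre}: an oriented edge $y$ has an origin $o(y)$, a terminus $t(y)$, and a reverse $\bar y$. The first lemma is a ping-pong criterion for temperedness. It rests on the familiar proof that a group acts amenably on the boundary of a tree when the edge stabilizers are amenable (see \cite[Section~5.2]{BO}). A related universal property of reduced amalgamated free products appears in \cite{Hasegawa}.

\begin{lemma}\label{lem:pingpong}
	Let $\Gamma$ act on a tree $X$ without inversions and with amenable edge stabilizers. Let $\pi$ be a unitary representation of $\Gamma$ on $\mathcal H$ whose restriction to each vertex stabilizer is tempered. Suppose there are projections $P_y$ on $\mathcal H$, indexed by the oriented edges of $X$, such that
	\begin{enumerate}
		\item $\pi(g)P_y\pi(g)^* = P_{gy}$ for all $g \in \Gamma$,
		\item $P_y + P_{\bar y} = 1$, and
		\item $P_yP_z = 0$ whenever $y \neq z$ and $o(y) = o(z)$.
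	\end{enumerate}
	Then $\pi$ is tempered.
\end{lemma}

\begin{proof}
	For a vertex $v$, set $R_v = 1 - \sum_{o(y) = v} P_y$. If $o(z) = t(y)$ and $z \neq \bar y$, then $P_z \leq 1 - P_{\bar y} = P_y$. Also $R_{t(y)} \leq P_y$. Therefore $R_v \leq P_y$ whenever $y$ points towards $v$. It follows that the projections $R_v$ are mutually orthogonal and commute with every $P_y$. They are permuted by $\Gamma$, so the range of $\sum_v R_v$ is invariant. On this range, $\pi$ is a direct sum of representations induced from tempered representations of vertex stabilizers, and hence is tempered. Passing to the orthogonal complement, we may assume $R_v = 0$ for all $v$.

	Let $S_k(v)$ be the set of edges $y$ which point away from $v$ and have $t(y)$ at distance $k$ from $v$. Now $P_y$ is the sum of the $P_z$ with $o(z) = t(y)$ and $z \neq \bar y$, so by induction $\sum_{y \in S_k(v)} P_y = 1$ for all $k \geq 1$. Put $S_{\leq n}(v) = S_1(v) \cup \cdots \cup S_n(v)$. Writing $E$ for the set of oriented edges of $X$, we obtain isometries
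	\begin{equation}
		V_{v,n} \colon \mathcal H \to \ell^2(E) \otimes \mathcal H, \qquad V_{v,n}\xi = n^{-1/2} \sum_{y \in S_{\leq n}(v)} \delta_y \otimes P_y\xi.
	\end{equation}
	If $y$ is an edge from $v$ to $v'$, then the symmetric difference of $S_{\leq n}(v)$ and $S_{\leq n}(v')$ is contained in $\{y, \bar y\} \cup S_n(v) \cup S_n(v')$. Hence $\|V_{v,n} - V_{v',n}\|^2 \leq 3/n$. Consequently $\|V_{v,n} - V_{v',n}\| \to 0$ for any two vertices $v$ and $v'$.

	Let $\sigma$ be the permutation representation of $\Gamma$ on $\ell^2(E)$. For $g \in \Gamma$,
	\begin{equation}
		V_{v,n}^*\big(\sigma(g) \otimes \pi(g)\big)V_{v,n} = V_{v,n}^*V_{gv,n}\pi(g) \longrightarrow \pi(g)
	\end{equation}
	in norm. So $\|\pi(x)\| \leq \|(\sigma \otimes \pi)(x)\|$ for all $x \in \mathbb C\Gamma$. Since the edge stabilizers are amenable, $\sigma$ is tempered, and then so are $\sigma \otimes \pi$ and $\pi$.
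\end{proof}

The projections will come from creation operators which commute with the edge groups. The use of such operators to control reduced norms is taken from \cite{GKMP, GK, GJKPR} and builds on \cite{Shl}. Here they are produced by averaging over F{\o}lner sets.

\begin{lemma}\label{lem:isometries}
	Let $(A_j)_{j \in J}$ be a countable family of countable amenable groups with MF embeddings $\rho_j$, and let $C \subseteq \cQ_\omega$ be a separable $C^*$-subalgebra containing the range of every $\rho_j$. There are isometries $T_j \in (\cQ \otimes \cT)_\omega$ such that
	\begin{enumerate}
		\item\label{iso1} $T_j + T_j^* \in (\cQ \otimes \cS)_\omega$,
		\item\label{iso2} $T_j^*xT_k = 0$ for all $x \in C$ and $j \neq k$,
		\item\label{iso3} $T_j^*xT_j = 0$ whenever $x \in C$ and $\tr(x\rho_j(a)) = 0$ for all $a \in A_j$, and
		\item\label{iso4} $T_j$ commutes with $\rho_j(A_j)$.
	\end{enumerate}
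\end{lemma}

\begin{proof}
	As $C$ is separable, there are unital subalgebras $M_{d_n} \subseteq \cQ$ such that every element of $C$ is represented by a sequence in $\prod_n M_{d_n}$. Relabel some of the generators of $\cT$ as $\ell_{j,i}$ for $j \in J$ and $i \in \mathbb N$. For $d = d_n$, choose a basis $b_1, \ldots, b_{d^2}$ of $M_d$ consisting of self-adjoint matrices which are orthonormal for the unnormalized trace. Then $\sum_i b_ixb_i = d\,\tr_d(x)1$ for $x \in M_d$. The elements $d^{-1/2}\sum_i b_i \otimes \ell_{j,i}$, for $n \in \mathbb N$, therefore define $L_j \in (\cQ \otimes \cT)_\omega$ with
	\begin{equation}
		L_j + L_j^* \in (\cQ \otimes \cS)_\omega \qquad \text{and} \qquad L_j^*xL_k = \delta_{jk}\tr(x)1, \quad x \in C.
	\end{equation}
	For a non-empty finite set $F \subseteq A_j$, put
	\begin{equation}
		T_{j,F} = |F|^{-1/2}\sum_{a \in F} \rho_j(a)L_j\rho_j(a)^*.
	\end{equation}
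	These elements satisfy \eqref{iso1} and \eqref{iso2}. If $x \in C$ and $|F| = |F'|$, then
	\begin{equation}
		T_{j,F}^*xT_{j,F'} = \frac1{|F|}\sum_{a \in F,\, b \in F'} \tr\big(x\rho_j(ba^{-1})\big)\,\rho_j(ab^{-1}).
	\end{equation}
	This gives \eqref{iso3}, and also $T_{j,F}^*T_{j,F'} = (|F \cap F'|/|F|)1$. In particular, $T_{j,F}$ is an isometry, and for $a \in A_j$,
	\begin{equation}
		\|\rho_j(a)T_{j,F}\rho_j(a)^* - T_{j,F}\|^2 = \|T_{j,aF} - T_{j,F}\|^2 = \frac{|aF \mathbin{\triangle} F|}{|F|}.
	\end{equation}
	So \eqref{iso4} holds approximately when the sets $F$ are F{\o}lner sets, and the $\epsilon$-test completes the proof.
\end{proof}

We recall the form of Bass--Serre theory which will be used (\cite[Section~I.5]{Serre}, \cite{Bass}). A graph of groups consists of a connected graph $Y$, vertex groups $G_v$, edge groups $A_y = A_{\bar y}$, and embeddings $\alpha_y \colon A_y \to G_{o(y)}$. Its path group $\Pi$ is generated by the groups $G_v$ and the oriented edges $y$, subject to
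\begin{equation}\label{eq:relations}
	\bar y = y^{-1} \qquad \text{and} \qquad y\,\alpha_{\bar y}(a)\,y^{-1} = \alpha_y(a), \quad a \in A_y.
\end{equation}
Fix a vertex $v_0$. Let $\Pi_v \subseteq \Pi$ be the set of products $g_0y_1g_1 \cdots y_ng_n$, where $y_1, \ldots, y_n$ is a path from $v_0$ to $v$, $g_0 \in G_{v_0}$, and $g_i \in G_{t(y_i)}$. The fundamental group is $\Gamma = \Pi_{v_0}$. It acts by left multiplication on the Bass--Serre tree, whose vertices are the pairs $(sG_v, v)$ with $s \in \Pi_v$ and whose oriented edges are the pairs $(s\alpha_y(A_y), y)$ with $s \in \Pi_{o(y)}$. Such an edge has origin $(sG_{o(y)}, o(y))$ and reverse $(sy\alpha_{\bar y}(A_y), \bar y)$.

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
	If $\Gamma$ has an MF embedding, restrict it to the vertex groups. The two embeddings of an edge group are conjugate in $\Gamma$, so they induce the same map on $K_0$.

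	Conversely, let $\phi_v$ be MF embeddings of the vertex groups, put $\rho_y = \phi_{o(y)} \circ \alpha_y$, and suppose $K_0(\rho_y) = K_0(\rho_{\bar y})$ for all $y$. We make two reductions, both of which preserve this hypothesis. First, subdivide each loop $y$ by a new vertex with group $A_y$ and MF embedding $\rho_y$. This leaves $\Gamma$ unchanged, so we may assume $Y$ has no loops. Second, attach a new vertex carrying the free group $\mathbb F_2$ along an edge with trivial group. This replaces $\Gamma$ by the larger group $\Gamma * \mathbb F_2$. By \cite{PS}, we may therefore assume that $\tr_\Gamma$ is the only trace on $C^*_\lambda(\Gamma)$. In view of Theorem~\ref{thm:HT}, it now suffices to construct a unital $^*$-homomorphism $C^*_\lambda(\Gamma) \to (\cQ \otimes \cS)_\omega$.

	Let $J$ contain exactly one edge from each pair $\{y, \bar y\}$. For $y \in J$, Theorem~\ref{thm:class} gives a unitary $w_y \in \cQ_\omega$ with
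	\begin{equation}
		w_y\rho_{\bar y}(a)w_y^* = \rho_y(a), \qquad a \in A_y.
	\end{equation}
	Apply Lemma~\ref{lem:isometries} to $(\rho_y)_{y \in J}$ and the $C^*$-algebra generated by the unitaries $w_y$ and the ranges of the $\phi_v$. This yields isometries $T_y$ for $y \in J$, and we set $T_{\bar y} = w_y^*T_y$. We claim that for any oriented edges $y$ and $z$ with origin $v$ and any $g \in G_v$,
	\begin{equation}\label{eq:orth}
		T_y^*\phi_v(g)T_z = 0 \quad \text{unless $y = z$ and $g \in \alpha_y(A_y)$}.
	\end{equation}
	If $y \neq z$, then also $\bar y \neq z$ as there are no loops, and Lemma~\ref{lem:isometries}\eqref{iso2} applies. Suppose $y = z$ and $g \notin \alpha_y(A_y)$, so that $\tr(\phi_v(g)\rho_y(a)) = 0$ for all $a \in A_y$. If $y \in J$, apply Lemma~\ref{lem:isometries}\eqref{iso3} to $\phi_v(g)$. If $\bar y \in J$, apply it to $x = w_{\bar y}\phi_v(g)w_{\bar y}^*$, noting that $\tr(x\rho_{\bar y}(a)) = \tr(\phi_v(g)\rho_y(a))$. This proves \eqref{eq:orth}.

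	Let $\mu$ be the semicircle law on $[-2, 2]$ and put $f(t) = \exp(2\pi i\,\mu([-2, t]))$. Then $f$ is continuous, $|f| = 1$, and $\int f\,d\mu = 0$. For $y \in J$, the unitary $u_y = f(T_y + T_y^*)$ lies in $(\cQ \otimes \cS)_\omega$ and commutes with $\rho_y(A_y)$. Hence the assignments
	\begin{equation}
		\pi(g) = \phi_v(g), \quad g \in G_v, \qquad \text{and} \qquad \pi(y) = u_yw_y, \quad y \in J,
	\end{equation}
	respect \eqref{eq:relations} and define a homomorphism $\pi$ from $\Pi$ to the unitary group of $(\cQ \otimes \cS)_\omega$. Represent $(\cQ \otimes \cT)_\omega$ faithfully and unitally on a Hilbert space. It remains to show that $\pi|_\Gamma$ is tempered.

	For $y \in J$, put $e_y = 1 - T_yT_y^*$ and define
	\begin{equation}
		q_y = T_yT_y^* \qquad \text{and} \qquad q_{\bar y} = \pi(y)^*e_y\pi(y).
	\end{equation}
	The range of $e_y$ is the wandering subspace in the Wold decomposition of $T_y$. For a unilateral shift $T$, the distribution of $T + T^*$ at a wandering unit vector is $\mu$. Thus $e_yu_ye_y = (\int f\,d\mu)e_y = 0$, so $u_y^*e_yu_y \leq T_yT_y^*$ and $q_{\bar y} \leq T_{\bar y}T_{\bar y}^*$. Altogether, for every oriented edge $y$, the projection $q_y$ commutes with $\rho_y(A_y)$ and satisfies
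	\begin{equation}\label{eq:q}
		q_y \leq T_yT_y^* \qquad \text{and} \qquad q_y + \pi(y)q_{\bar y}\pi(y)^* = 1.
	\end{equation}

	To the edge $(s\alpha_y(A_y), y)$ of the Bass--Serre tree, assign the projection $\pi(s)q_y\pi(s)^*$. This assignment is well defined and $\Gamma$-equivariant. By \eqref{eq:q}, opposite edges receive complementary projections. The edges with origin $(sG_v, v)$ are the pairs $(sg\alpha_y(A_y), y)$ with $o(y) = v$ and $g \in G_v$, and distinct ones receive orthogonal projections by \eqref{eq:orth} and \eqref{eq:q}. Finally, the restriction of $\pi$ to the vertex stabilizer $sG_vs^{-1}$ is conjugate to $\phi_v$ and so is tempered. Lemma~\ref{lem:pingpong} shows that $\pi|_\Gamma$ is tempered.
\end{proof}

\section{The proofs of Theorems~\ref{thm:main} and~\ref{thm:graph}}

The aim now is to find MF embeddings whose effect on $\Kam(G)$ is given by the trace. We begin with a form of Dixmier's averaging argument. What matters is that the number of unitaries does not depend on the size of the matrices.

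\begin{lemma}\label{lem:dixmier}
	Let $x_1, \ldots, x_r \in \cQ_\omega$, let $e \in \cQ_\omega$ be a projection with $\tr(e) = 0$, and let $m \in \mathbb N$ and $\epsilon > 0$. There are $w_1, \ldots, w_m \in \cQ_\omega$ such that, for all $i$, $l$, and $l'$,
	\begin{equation}
		\|w_l^*x_iw_{l'} - \delta_{ll'}\tr(x_i)e\| \leq \epsilon.
	\end{equation}
\end{lemma}

\begin{proof}
	We may assume the $x_i$ are self-adjoint contractions. Suppose $x \in M_d$ is self-adjoint and $u$ is a unitary which reverses the order of its eigenvalues. Each eigenvalue of $\frac12(x + u^*xu)$ is the mean of an eigenvalue of $x$ at or below the median and one at or above it. So the diameter of the spectrum is at least halved. Moreover, no average of unitary conjugates increases this diameter. Choose $k$ with $2^{1-k} \leq \epsilon$ and put $N = 2^{rk}$. Given $r$ self-adjoint contractions in $M_d$, we apply the halving step $k$ times to each of them in turn. This produces $u_1, \ldots, u_N \in U(d)$ such that each of the $r$ matrices $x$ satisfies
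	\begin{equation}
		\Big\|\frac1N\sum_{j=1}^N u_j^*xu_j - \tr_d(x)1\Big\| \leq \epsilon.
	\end{equation}

	Represent the $x_i$ by self-adjoint contractions $x_{i,n}$ in unital subalgebras $M_{d_n} \subseteq \cQ$, and choose unitaries $u_{j,n} \in M_{d_n}$ as above. Factor $\cQ$ as $M_{d_n} \otimes M_N \otimes M_m \otimes \cQ$ and set
	\begin{equation}
		z_{l,n} = N^{-1/2}\sum_{j=1}^N u_{j,n} \otimes e_{j1} \otimes e_{l1} \otimes 1 \qquad \text{and} \qquad p_n = 1 \otimes e_{11} \otimes e_{11} \otimes 1.
	\end{equation}
	The resulting elements $z_l, p \in \cQ_\omega$ satisfy $\|z_l^*x_iz_{l'} - \delta_{ll'}\tr(x_i)p\| \leq \epsilon$. As $\tr(p) = 1/(Nm) > \tr(e)$, there is $s \in \cQ_\omega$ with $s^*s = e$ and $ss^* \leq p$. Take $w_l = z_ls$.
\end{proof}

The next lemma is an absorption result in the tradition of the theorems of Voiculescu and Kasparov. No nuclearity or lifting property is required of $\phi$. This is essential, since MF embeddings of non-amenable groups do not have completely positive lifts. We write $M(D)$ for the multiplier algebra of $D$.

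\begin{lemma}\label{lem:absorb}
	Let $B$ be a separable unital $C^*$-algebra and let $\phi \colon B \to \cQ_\omega$ be a unital $^*$-homomorphism such that $\tau = \tr \circ \phi$ is faithful. Let $D$ be a separable AF algebra, let $\iota \colon D \to \cQ_\omega$ be a $^*$-homomorphism with $\tr \circ \iota = 0$, and let $\pi \colon B \to M(D)$ be a unital $^*$-homomorphism. Then there is a $^*$-homomorphism $\theta \colon D \to \cQ_\omega$ with $K_0(\theta) = K_0(\iota)$, $\tr \circ \theta = 0$, and
	\begin{equation}\label{eq:absorb}
		\phi(b)\theta(x) = \theta(\pi(b)x), \qquad b \in B,\ x \in D.
	\end{equation}
\end{lemma}

\begin{proof}
	We first approximate completely positive maps $\beta \colon B \to M_n$. The formula $b \otimes e_{ij} \mapsto \beta(b)_{ij}$ defines a positive functional on $B \otimes M_n$. This algebra acts faithfully on $L^2(B, \tau)^n$, so the functional is a weak$^*$ limit of finite sums of vector functionals given by vectors in $B^n$. Hence $\beta$ is a point-norm limit of maps of the form $b \mapsto \sum_l \sum_{i,j} \tau(b_{li}^*bb_{lj})e_{ij}$. Write $e_{ij} = e_{1i}^*e_{1j}$ and treat direct summands separately. We see that every completely positive map from $B$ into a finite dimensional $C^*$-algebra $F$ is a point-norm limit of maps
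	\begin{equation}\label{eq:cp}
		b \longmapsto \sum_{l=1}^m \sum_{i,j=1}^n \tau(b_{li}^*bb_{lj})\,c_{li}^*c_{lj}, \qquad b_{li} \in B,\ c_{li} \in F.
	\end{equation}
	The same is then true when $F$ is a unital AF algebra, since its identity map is a point-norm limit of completely positive projections onto finite dimensional subalgebras.

	Let $(p_k)$ be an increasing approximate unit of projections for $D$. Fix $k$, a finite set $\mathcal F \subseteq B$ containing $1$, and $\epsilon \in (0,1)$. Approximate $b \mapsto p_k\pi(b)p_k$ on $\mathcal F$ to within $\epsilon/2$ by a map \eqref{eq:cp} with $F = p_kDp_k$. Apply Lemma~\ref{lem:dixmier}, with a sufficiently small tolerance, to the projection $e = \iota(p_k)$ and the elements $\phi(b_{li}^*bb_{l'j})$ for $b \in \mathcal F$. Then $v = \sum_{l,j} \phi(b_{lj})w_l\iota(c_{lj})$ satisfies
	\begin{equation}
		\|v^*\phi(b)v - \iota(p_k\pi(b)p_k)\| < \epsilon, \qquad b \in \mathcal F.
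	\end{equation}
	In particular, $\|v\| \leq 2$. The $\epsilon$-test now gives a single element $v \in \cQ_\omega$ such that $\iota(p_k)v^*\phi(b)v\iota(p_k) = \iota(p_k\pi(b)p_k)$ for all $k$ and all $b \in B$. It follows that
	\begin{equation}\label{eq:v}
		\iota(x)^*v^*\phi(b)v\iota(x') = \iota(x^*\pi(b)x'), \qquad b \in B,\ x, x' \in D.
	\end{equation}

	Define $\theta(x) = v\iota(x)v^*$. Taking $b = 1$ in \eqref{eq:v} shows that $\theta$ is a $^*$-homomorphism. It also shows that for each projection $p \in D$, the partial isometry $v\iota(p)$ implements an equivalence between $\iota(p)$ and $\theta(p)$. As $D$ is AF, we get $K_0(\theta) = K_0(\iota)$ and $\tr \circ \theta = 0$. Finally, let $z = \phi(b)v\iota(x) - v\iota(\pi(b)x)$. By \eqref{eq:v}, each of the four terms in the expansion of $z^*z$ equals $\pm\iota(x^*\pi(b^*b)x)$, and they cancel. So $z = 0$, and \eqref{eq:absorb} follows.
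\end{proof}

We can now correct the $K$-theory. Perturbing a map by a Cuntz pair over the trace-kernel ideal is a technique from \cite{Sch20}, where it is applied to nuclear maps. The $\gamma$-element was used by Dadarlat in \cite{Dadarlat} to produce approximate representations with non-trivial $K$-theoretic invariants; here it serves to cancel such invariants.

\begin{proposition}\label{prop:correct}
	If $G$ is a countable MF group with a $\gamma$-element, then $G$ has an MF embedding $\psi$ such that $K_0(\psi)(x) = \tr_G(x)[1]$ for all $x \in \Kam(G)$.
\end{proposition}

\begin{proof}
	Put $B = C^*_\lambda(G)$, fix an MF embedding $\phi$ of $G$, and define
	\begin{equation}
		f \colon \Kam(G) \to K_0(\cQ_\omega), \qquad f(x) = \tr_G(x)[1] - K_0(\phi)(x).
	\end{equation}
	This makes sense because $\tr_G(x) \in \mathbb Q$. The range of $f$ is countable and is annihilated by $\tr$. Since $K_0(\cQ_\omega)$ is totally ordered, there is a sequence $t_i \geq 0$ in $K_0(\cQ_\omega)$ whose non-zero terms form a basis for the rational span of this range.

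	Let $\mathcal K$ denote the compact operators and put $D = \bigoplus_{i \geq 1} \cQ \otimes \mathcal K$, so that $K_0(D) = \bigoplus_{i \geq 1} \mathbb Q$. Let $r_i$ be the projection $1 \otimes e_{11}$ in the $i$th summand. We construct $\iota \colon D \to \cQ_\omega$ with $[\iota(r_i)] = t_i$. Represent $t_i$ by non-negative rational numbers $t_{i,n}$, and note that $\lim_{n \to \omega} t_{i,n} = 0$. Let $k_n$ be the largest integer $k \in [0, n]$ with $k\sum_{i \leq k} t_{i,n} \leq 1$. Then $k_n \to \infty$ along $\omega$. As non-zero corners of $\cQ$ are isomorphic to $\cQ$, there are $^*$-homomorphisms
	\begin{equation}
		\iota_n \colon \bigoplus_{i \leq k_n} \cQ \otimes M_{k_n} \to \cQ \qquad \text{with} \qquad \tr(\iota_n(r_i)) = t_{i,n}, \quad i \leq k_n.
	\end{equation}
	They define $\iota$ on a dense subalgebra of $D$, and hence on $D$. We have $\tr \circ \iota = 0$, and taking coordinates in the chosen basis gives $f = K_0(\iota) \circ f'$ for a homomorphism $f' \colon \Kam(G) \to K_0(D)$.

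	By Theorem~\ref{thm:gamma}, some $\kappa \in KK(B, D)$ induces $f'$ on $\Kam(G)$. As $D$ is stable, $\kappa$ is represented by a Cuntz pair (\cite[Section~17.6]{Blackadar}). That is, there are $^*$-homomorphisms $\pi_0, \pi_1 \colon B \to M(D)$ which agree modulo $D$ and have the following property. Let
	\begin{equation}
		E = \{(b, \pi_0(b) + x) : b \in B,\ x \in D\} \subseteq B \oplus M(D)
	\end{equation}
	and define $\sigma_0, \sigma_1 \colon B \to E$ by $\sigma_i(b) = (b, \pi_i(b))$. Then $K_0(\sigma_1) - K_0(\sigma_0)$ is the composition of $\kappa_*$ with the inclusion $K_0(D) \to K_0(E)$.

	Since $\pi_0$ need not be unital, we adjoin a new unit to $B$. The map $b \mapsto \phi(b) \oplus 0$ extends to a unital $^*$-homomorphism $B^+ \to M_2(\cQ_\omega)$ which induces a faithful trace on $B^+ \cong B \oplus \mathbb C$. As $M_2(\cQ_\omega) \cong \cQ_\omega$, Lemma~\ref{lem:absorb} applies to this map, to $\iota \oplus 0$, and to the unital extension of $\pi_0$. It gives $\theta \colon D \to M_2(\cQ_\omega)$, and by \eqref{eq:absorb},
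	\begin{equation}
		\Theta \colon E \to M_2(\cQ_\omega), \qquad \Theta(b, \pi_0(b) + x) = (\phi(b) \oplus 0) + \theta(x),
	\end{equation}
	is a $^*$-homomorphism. Put $\psi' = \Theta \circ \sigma_1$. Since $\Theta \circ \sigma_0 = \phi \oplus 0$ and $\Theta|_D = \theta$, we have
	\begin{equation}
		K_0(\psi')(x) = K_0(\phi)(x) + K_0(\iota)(\kappa_*(x)) = \tr_G(x)[1], \qquad x \in \Kam(G).
	\end{equation}
	Also $\psi'$ and $\phi \oplus 0$ induce the same trace, because the trace vanishes on $\theta(D)$. Taking $x = [1]$ and using cancellation, we may conjugate $\psi'$ by a unitary so that $\psi'(1) = 1 \oplus 0$. Then $\psi' = \psi \oplus 0$ for the required MF embedding $\psi$.
\end{proof}

Without a $\gamma$-element, part of the obstruction can still be removed by complex conjugation.

\begin{proposition}\label{prop:conj}
	Every countable MF group $G$ has an MF embedding $\psi$ with the following property. If $A \leq G$ is torsion-free and amenable and $H_{4k}(A; \mathbb Q) = 0$ for all $k \geq 1$, then $K_0(\psi|_{C^*_\lambda(A)})(x) = \tr_A(x)[1]$ for all $x \in K_0(C^*_\lambda(A))$.
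\end{proposition}

\begin{proof}
	Let $c$ be the conjugate-linear automorphism of $C^*_\lambda(G)$ which fixes each $\lambda^G_g$. Let $c'$ be the conjugate-linear automorphism of $\cQ_\omega$ given by entrywise conjugation of matrices; it acts trivially on $K_0$. If $\phi$ is an MF embedding of $G$, then so is $\bar\phi = c' \circ \phi \circ c$. Let $\psi$ be the composition of $\phi \oplus \bar\phi$ with the isomorphism $M_2(\cQ_\omega) \cong \cQ_\omega$ induced by $M_2(\cQ) \cong \cQ$. Then
	\begin{equation}\label{eq:conj}
		K_0(\psi) = \tfrac12 K_0(\phi) \circ (1 + c_*).
	\end{equation}

	For $A$ as in the statement, the assembly map $K_0(BA) \to K_0(C^*_\lambda(A))$ is an isomorphism by \cite{HK}. It commutes with complex conjugation, as the Mishchenko bundle is the complexification of its real counterpart (see \cite{BaumKaroubi}). The Chern character identifies $K_0(BA) \otimes \mathbb Q$ with $\bigoplus_{j \geq 0} H_{2j}(A; \mathbb Q)$, and conjugation acts on the $j$th summand by $(-1)^j$. The summands with $j$ even and positive vanish, and the summand with $j = 0$ corresponds to $\mathbb Q[1]$. Hence $x + c_*(x)$ is a multiple of $[1]$ in $K_0(C^*_\lambda(A)) \otimes \mathbb Q$ for every $x$. By \eqref{eq:conj}, $\psi$ sends $x$ to a rational multiple of $[1]$, and applying $\tr$ identifies the multiple as $\tr_A(x)$.
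\end{proof}

The main results follow by combining these two propositions with Theorem~\ref{thm:criterion}.

\begin{proof}[Proof of Theorem~\ref{thm:graph}]
	Choose an MF embedding of each vertex group, using Proposition~\ref{prop:correct} in case~\ref{cond:gamma} and Proposition~\ref{prop:conj} in case~\ref{cond:hom}. For each edge group $A$, both of the induced maps $K_0(C^*_\lambda(A)) \to K_0(\cQ_\omega)$ are $x \mapsto \tr_A(x)[1]$. So Theorem~\ref{thm:criterion} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
	The group $G *_A H$ acts on its Bass--Serre tree, and countable subgroups of exact groups embed coarsely into Hilbert space. It is therefore enough to treat a group $\Gamma$ acting on a tree, under the weaker hypothesis on the vertex stabilizers. By locality, we need only show that each countable subgroup $\Gamma_0 \leq \Gamma$ is MF. The convex hull of a $\Gamma_0$-orbit is a countable invariant subtree. So $\Gamma_0$ is the fundamental group of a countable graph of countable groups, whose edge groups are amenable and whose vertex groups are MF and embed coarsely into Hilbert space. These vertex groups have $\gamma$-elements, and Theorem~\ref{thm:graph} applies.
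\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:3mfd}]
	We refer to \cite{AFW} for the facts about $3$-manifolds used below. By locality and Scott's core theorem, we may assume the manifold is compact. A manifold with boundary is a retract of its double, so we may assume it is closed. Passing to a double cover, we may assume it is orientable. By the prime decomposition and geometrization, its group is then the fundamental group of a finite graph of groups, with edge groups trivial or $\mathbb Z^2$, whose vertex groups come from Seifert fibered manifolds or finite volume hyperbolic manifolds. By Theorem~\ref{thm:graph}\ref{cond:hom}, it suffices to show that these vertex groups are MF.

	In the hyperbolic case, the group virtually embeds into a right-angled Artin group (\cite{Agol, Wise}), and so it is MF by \cite{MT}. A compact Seifert fibered manifold is finitely covered by an orientable circle bundle over an orientable surface. The group of such a bundle is amenable, or is of the form $\mathbb F_n \times \mathbb Z$, or is an amalgam of two groups of this form over $\mathbb Z^2$. The last case occurs when the base is closed of genus at least two, and is seen by cutting the base along an essential separating curve. These groups are MF by \cite{TWW}, \cite{MT}, and Theorem~\ref{thm:graph}, respectively.
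\end{proof}

\begin{remark}\label{rem:left}
	By locality and Theorem~\ref{thm:criterion}, Conjecture~\ref{conj} is equivalent to the following statement: any two countable MF groups with a common amenable subgroup $A$ have MF embeddings which agree on $K_0(C^*_\lambda(A))$. We have not proved this in general, even for $A = \mathbb Z/2$. By Theorem~\ref{thm:graph}, in a countable counterexample one of the factors would be an MF group without a $\gamma$-element, and hence without a coarse embedding into Hilbert space. In addition, $A$ would have torsion or non-zero rational homology in some positive degree divisible by four. The $\gamma$-element enters our argument only through Theorem~\ref{thm:gamma}, so condition~\ref{cond:gamma} may be replaced by the conclusion of that theorem.
\end{remark}

\end{document}
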